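\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\text{\rm d}}
\newcommand{\mc}{\mathcal}
\newcommand{\fc}{f^{c}}
\newcommand{\tg}{\tilde{g}}

\begin{document}

\title[Blow-up for the homogeneous Boltzmann equation]{Finite time blow-up for the homogeneous Boltzmann equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{abstract}
We show that smooth solutions of the spatially homogeneous, elastic Boltzmann equation with Grad cut-off can blow up in finite time in dimension three. For every $-1<\lambda<0$ and $p>1$ we construct a smooth collision kernel, bounded above and below by multiples of $|u|^{\lambda}$, and a positive radial Schwartz datum for which the $L^p$-norm of the solution becomes infinite in finite time. The kernel can be taken arbitrarily close on average to the isotropic kernel $|u|^\lambda$, for which blow-up is excluded by the monotonicity of the Fisher information. For $\lambda=0$ no kernel of this size allows blow-up. The singularity is produced by evaporative cooling: a Maxwellian core shrinks by losing its fastest particles to thin shells in velocity space, and the shells reproduce themselves at smaller and smaller scales.
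\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A dilute gas whose state does not depend on position is described by a velocity density $f(t,v)\ge0$, $v\in\R^3$, which solves
\begin{equation}\label{boltz}
\partial_t f=Q(f,f)=Q^+(f,f)-Q^-(f,f).
\end{equation}
The interaction enters through a collision kernel $B$, a function of the relative velocity $u$ and of the scattering angle. Under Grad's cut-off one assumes that $B$ is integrable in the angle and of size $|u|^\lambda$. The potential is called hard, Maxwellian or soft according to whether $\lambda$ is positive, zero or negative.

For hard potentials and Maxwell molecules the $L^p$-theory of \eqref{boltz} rests on the fact that $Q^+$ behaves like a convolution. Young's inequality for $Q^+$ has the conserved $L^1$-norm as one of its factors, and this leads to the propagation of $L^p$-norms. For soft potentials Alonso, Carneiro and Gamba \cite{ACG} proved the corresponding Hardy-Littlewood-Sobolev inequality,
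\begin{equation}\label{HLS}
\|Q^+(f,g)\|_{L^r}\le C\,\|f\|_{L^p}\|g\|_{L^q},\qquad \tfrac1p+\tfrac1q=1+\tfrac\lambda3+\tfrac1r .
\end{equation}
When $r=p$, the second factor is a norm in $L^{3/(3+\lambda)}$, which mass, energy and entropy do not control. Thus \eqref{HLS} gives $L^p$-bounds only for a short time, however small $|\lambda|$ may be.

\subsection{Aim of the paper}
We ask whether this is a defect of the estimate or a property of the equation. Imbert, Silvestre and Villani \cite{ISV} recently obtained a global $L^3$-bound for the classical kernels from the monotonicity of the Fisher information. Their criterion involves the derivative of $B$ with respect to $|u|$. It is natural to hope for a theory which, like \eqref{HLS} and the $H$-theorem, uses only the size of $B$.

We prove that no such theory exists. In the physical dimension, for arbitrarily mild soft potentials, there are smooth kernels comparable to $|u|^\lambda$ for which a smooth solution blows up. The blow-up can be seen in $L^p$ with $p$ as close to $1$ as we wish.

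\section{Main Results}

\subsection{Preliminaries}
Let $\dd\omega$ be the uniform probability measure on $S^2$, and put
\[
u=v-v_*,\qquad v'=v-\tfrac12(u-|u|\omega),\qquad v_*'=v+v_*-v',\qquad \tau=\tfrac12(1-\hat u\cdot\omega).
\]
The variable $\tau$ is uniformly distributed on $[0,1]$, and $|v'-v|^2=|v_*'-v_*|^2=\tau|u|^2$. For a kernel $B=B(|u|,\tau)$ the collision operator is
\[
Q(f,g)(v)=\int_{\R^3}\int_{S^2}\bigl(f(v')g(v_*')-f(v)g(v_*)\bigr)B\dd\omega\dd v_* ,
\]
and its weak form is
\begin{equation}\label{weak}
\int Q(f,f)\,\psi\dd v=\frac12\iiint f(v)f(v_*)\bigl(\psi(v')+\psi(v_*')-\psi(v)-\psi(v_*)\bigr)B\dd\omega\dd v_*\dd v .
\end{equation}
We shall speak of particles, collisions and their rates. Such statements always refer to the integral \eqref{weak}, restricted to the indicated velocities and to the indicated part of $B$. For instance, the rate of a class of collisions \emph{for a particle at $v$} is the integral of $f(v_*)B$ over that class.

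Write $\nu_f=|f|*|\cdot|^\lambda$, and let $L^1_2$ be the space $L^1$ with weight $1+|v|^2$. The local theory is standard.

\begin{lemma}\label{cauchy}
Let $-3<\lambda\le0$ and $0\le B\le C|u|^\lambda$. For $0\le f_0\in L^1_2\cap L^\infty$, equation \eqref{boltz} has a unique maximal solution $f\in C^1([0,T);L^1_2\cap L^\infty)$ with datum $f_0$. It is nonnegative and conserves mass and energy. It is radial if $f_0$ is radial, and smooth if $f_0$ is a Schwartz function. If $T<\infty$, then $\|\nu_{f(t)}\|_{L^\infty}$ is unbounded on $[0,T)$.
\end{lemma}

\begin{proof}
In $Q^+(f,g)$ we bound $f$ by its supremum where $\tau\le\frac12$, and $g$ by its supremum where $\tau>\frac12$. We have $|v_*'-v|^2=(1-\tau)|u|^2$ and $|v'-v|^2=\tau|u|^2$. The radial change of variables of \cite[Section 3]{ACG} therefore gives
\[
\|Q(f,g)\|\le C\bigl(\|f\|\,\|\nu_g\|_{L^\infty}+\|g\|\,\|\nu_f\|_{L^\infty}\bigr)
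\]
in the norm of $L^\infty$. The same bound in $L^1_2$ follows from $|v'|^2\le|v|^2+|v_*|^2$. Since $\|\nu_f\|_{L^\infty}\le C\|f\|_{L^1\cap L^\infty}$, \eqref{boltz} is an ordinary differential equation in $L^1_2\cap L^\infty$, and Gronwall's lemma gives the continuation criterion. Positivity follows by integrating the loss term exponentially. Finally, $Q$ commutes with rotations and translations. This gives the symmetry, and shows that derivatives of $f$ solve linear equations to which the same bound applies.
\end{proof}

\subsection{Description of the results}
We prove the following.

\begin{theorem}\label{main}
Let $-1<\lambda<0$, $1<p<\infty$ and $\varepsilon>0$. There exist $K>1$, a bounded smooth function $h:(0,\infty)\times[0,1]\to[0,\infty)$ with
\[
h(Kr,\tau)=h(r,\tau)\qquad\text{and}\qquad\int_1^K\!\!\int_0^1h(r,\tau)\dd\tau\,\frac{\dd r}{r}\le\varepsilon,
\]
and a positive radial Schwartz function $f_0$ on $\R^3$, with the following property. For the kernel
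\[
B(|u|,\tau)=|u|^\lambda\bigl(1+h(|u|,\tau)\bigr),
\]
the solution of \eqref{boltz} with datum $f_0$ has a finite maximal time of existence $T$, and
\[
\lim_{t\to T}\|f(t)\|_{L^p(\R^3)}=\infty .
\]
\end{theorem}

The solution is smooth on $[0,T)\times\R^3$, and it keeps its mass and energy. The condition $\lambda<0$ cannot be relaxed to $\lambda=0$: in that case $\nu_f$ is the mass, and Lemma \ref{cauchy} gives $T=\infty$ for every bounded kernel. The perturbation $h$ cannot be removed either. For $h=0$ the Fisher information is non-increasing \cite{ISV}, so $\|f\|_{L^3}$ and $\nu_f$ remain bounded. By Sobolev's inequality, the Fisher information of our solution blows up if $p\le3$.

\smallskip
{\bf Remark.} The kernel is constructed for the purpose. It is not a product of a function of $|u|$ and a function of $\tau$, it does not come from an intermolecular potential, and $\sup h$ is very large. We do not treat $\lambda\le-1$.

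\smallskip
The mechanism is as follows. Most of the mass sits in a Maxwellian core of small width $w$, kept in equilibrium by the isotropic part of the kernel. Far from the core lie thin shells of small mass and of radii $R_m\sim K^{-m}$. A particle in the $m$-th shell can collide with the core in two ways. In a \emph{kick}, it sends a core particle to the next shell and moves to a neighbouring position from which it can kick again. In an \emph{ejection}, both particles are sent to radii where they are almost inert. Ejections have a much larger cross section than kicks, but they require the core particle to be faster than a threshold $\rho_m\sim K^{-m}$.

While the core is hot compared with $\rho_m$, the particles that reach the $m$-th shell are ejected, and each takes with it a core particle of exceptionally large energy. The core cools and loses very little mass. Once it is cold compared with $\rho_m$, the ejections stop, and the $m$-th shell fills up and starts feeding the next one. In each generation $w$ is divided by $K$, while the collision rates are multiplied by almost $K^{|\lambda|}$. The generations therefore accumulate in finite time.

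In Section 3 we define the kernel. Section 4 contains the relaxation lemma for the core. In Section 5 we follow the solution through one generation, and in Section 6 we iterate.

\subsection{Related literature}
Pointwise and $L^p$-bounds for hard potentials with cut-off go back to Carleman \cite{Ca}, Arkeryd \cite{Ar} and Gustafsson \cite{Gu}; see also Mouhot and Villani \cite{MV}. Toscani and Villani \cite{TV} treated soft potentials with the singularity at $u=0$ removed. The use of the Fisher information to exclude blow-up was introduced by Guillen and Silvestre \cite{GS} for the Landau equation and extended to the Boltzmann equation in \cite{ISV}.

Blow-up is known for the equation without loss term \cite{ACI} and for the bosonic Nordheim equation \cite{EV}, whose collision operator is cubic. For spatially inhomogeneous equations with $\sqrt3<\lambda\le2$, singularities were recently built from Euler implosions, by Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCG} for the Landau equation and by Jiang, Shao, Wei, Zhang and Zhou \cite{JSW} for the cut-off Boltzmann equation. Those solutions concentrate in space and remain bounded in $L^\infty$. We know of no earlier example of blow-up for \eqref{boltz} in three dimensions.

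Three ideas behind the construction come from elsewhere. Raising the phase space density by removing the fastest particles is the evaporative cooling of atomic physics \cite{He,LRW}, where the removal is performed by an external apparatus. Designing an interaction so that a solution builds a smaller and faster copy of itself is the strategy of Tao \cite{Ta} for an averaged Navier-Stokes equation. A specially designed Boltzmann kernel was used by Silvestre \cite{Si} to show that the entropy production need not be monotone.

\section{The Collision Kernel}

\subsection{Construction}
Fix $-1<\lambda<0$ and $k=\lceil100/(1+\lambda)\rceil$. We use three large parameters, chosen in this order: a multiple $K$ of $10$, then $\eta$, then $M$. Put
\begin{gather*}
\Lambda=K^{|\lambda|},\qquad q=K^2/10,\qquad \theta=K^2/\eta^{2},\qquad D=e^{300\eta^2},\qquad H=e^{\eta^{3/2}},\\
A=M^{|\lambda|/4},\qquad \delta=M^{-k/|\lambda|-1/2}.
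\end{gather*}
Note that $\Lambda\le K$ and $\delta^{1+\lambda}\le M^{-100}$. Constants $c,C$ depend only on $\lambda$, and constants $C_K$ depend also on $K$. The symbol $\lesssim$ allows dependence on $\lambda,K,\eta$ but not on $M$, and $o(1)$ refers to $M\to\infty$ with $K,\eta$ fixed.

For $m\in\Z$ and $0\le i\le q$ let
\[
\rho_m=K^{-m},\quad R_m=\frac{\rho_m}{\delta},\quad \kappa_m=\Lambda^m=(\delta R_m)^\lambda,\quad
y_{m,i}(v)=\frac{|v|^2-R_m^2+iR_{m+1}^2}{2R_m\rho_m}.
\]
Thus $y_{m,i}$ is essentially the signed distance to the sphere of radius $R_m\sqrt{1-iK^{-2}}$, in units of $\rho_m$.

Take a smooth function $\chi$ with $\mathbf 1_{[-1,1]}\le\chi\le\mathbf 1_{[-2,2]}$, and put $\chi_M(y)=\chi(y/M)-\chi(y/2)$. Then $0\le\chi_M\le1$, $\chi_M$ is supported in $2\le|y|\le2M$, and $\chi_M=1$ for $4\le|y|\le M$. Take smooth probability densities $\chi_0$ and $\mathsf e$, supported in $[-\frac1{10},\frac1{10}]$ and $[\frac13,\frac23]$ respectively. Let
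\[
\mathsf k_m(|u|,\tau)=\frac{|u|^2}{2R_{m+1}\rho_{m+1}}\,\chi_0\Bigl(\frac{\tau|u|^2-R_{m+1}^2}{2R_{m+1}\rho_{m+1}}\Bigr).
\]
For $0.9R_m\le|u|\le1.1R_m$ this is a probability density in $\tau$. It is bounded by $C_K/\delta$, and on its support $|y_{m+1,0}(v'-v)|\le\frac1{10}$. Our kernel is
\begin{equation}\label{kernel}
B=A|u|^\lambda+\sum_{m\in\Z}B_m,\qquad
B_m=\kappa_m\sum_{i=0}^{q-1}\Bigl[\chi\bigl(y_{m,i}(u)\bigr)\,\mathsf k_m+D\,\chi_M\bigl(y_{m,i}(u)\bigr)\,\mathsf e(\tau)\Bigr].
\end{equation}
We call $A|u|^\lambda$ the \emph{background}, and we call collisions governed by $B_m$ \emph{window collisions of level $m$}. The two terms in the bracket are the \emph{kicks} and the \emph{ejections}. For $M$ large the windows with different $(m,i)$ are disjoint. By construction,
\begin{equation}\label{scaling}
B(|u|/K,\tau)=\Lambda\,B(|u|,\tau).
\end{equation}
Hence $B=A|u|^\lambda(1+h)$ with $h\ge0$ smooth, bounded and periodic in $\log|u|$. The windows of one level have logarithmic measure $\lesssim M\delta$, so
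\begin{equation}\label{smallh}
\int_1^K\!\!\int_0^1h\dd\tau\,\frac{\dd r}r\lesssim M\delta^{1+\lambda}=o(1).
\end{equation}

\subsection{Collisions of radial distributions}
From now on all densities are radial. Consider two particles with speeds $a\le b$ and independent uniformly distributed directions, and let $\langle\cdot\rangle$ be the average over the directions.

\begin{lemma}\label{geometry}
The following holds, with $v'$ denoting either of the outgoing velocities.
\begin{enumerate}
\item[(i)] $|u|^2$ is uniformly distributed on $[(b-a)^2,(b+a)^2]$. In particular $\langle|u|^{-s}\rangle\le C_s\,b^{-s}$ for $0\le s<2$.
\item[(ii)] The window rate $W(a,b)=\bigl\langle\sum_m\int B_m\dd\omega\bigr\rangle$ satisfies
\[
W(a,b)\lesssim(\delta b)^\lambda\min\{1,M\delta b/a\}.
\]
\item[(iii)] For given incoming velocities, and for collisions of any one type, the probability that $|v'|\le r$ is $\lesssim r/b$.
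\item[(iv)] We have
\[
\Bigl\langle\int\frac{|u|^\lambda}{|v'|}\dd\omega\Bigr\rangle\le Cb^{\lambda-1},\qquad
\Bigl\langle\sum_m\int\frac{B_m}{|v'|}\dd\omega\Bigr\rangle\lesssim M\delta^{1+\lambda}\log(1/\delta)\,\frac{b^\lambda}{a}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because the cosine of the angle between the two directions is uniformly distributed. The windows of level $m$ have length $\lesssim M\delta R_m^2$ in the variable $|u|^2$. So this level contributes $\lesssim M\delta\kappa_mR_m^2/(ab)$ to $W$, and it contributes nothing unless $R_m\le3b$. Summing gives $W\lesssim M\delta(\delta b)^\lambda b/a$. If $a\le b/2$, then $|u|\ge b/2$ and so $W\lesssim(\delta b)^\lambda$. This proves (ii).

In a background collision $v'$ is uniformly distributed on the sphere of radius $|u|/2$ centered at $V=(v+v_*)/2$. In a window collision with given $\tau$ it is uniformly distributed on a circle of radius $|u|\sqrt{\tau(1-\tau)}\ge|u|/(2K)$. In both cases the probability of $|v'|\le r$ is $\lesssim r/|u|$. If $|u|\le b/4$ then $|v'|\ge b/2$. This proves (iii).

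For the background, the mean of $1/|v'|$ is $1/\max\{|V|,|u|/2\}\le C/b$, which gives the first bound in (iv). For a window collision the angular density is $\lesssim1/\delta$, so the probability of $|v'|\le r$ is $\lesssim\min\{r/|u|,\,r^2/(\delta|u|^2)\}$. The mean of $1/|v'|$ is therefore $\lesssim\log(1/\delta)/R_m$. We multiply by the rate of level $m$ and sum over $R_m\le3b$, using $1+\lambda>0$.
\end{proof}

\section{Fast Relaxation to Maxwellians}

Let $Q_0$ be the collision operator with kernel $|u|^\lambda$. We consider Lipschitz curves $t\mapsto g(t)\in L^1$ of nonnegative radial functions such that
\begin{equation}\label{almost}
\int g\ge\tfrac14,\qquad\int\bigl(|v|^{-1}+|v|^4\bigr)g\le C_0,\qquad\|\partial_tg-A\,Q_0(g,g)\|_{L^1}\le C_0 .
\end{equation}

\begin{lemma}\label{relax}
Let $A_n\to\infty$, and let $g_n$ satisfy \eqref{almost} on $[-A_n^{-1/2},0]$ with $A=A_n$ and a fixed $C_0$. Then every weak limit point of $g_n(0)$ is a centered Maxwellian.
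\end{lemma}

\begin{proof}
Consider $g_n(t/A_n)$ on $[-A_n^{1/2},0]$. By Lemma \ref{geometry}(i), after averaging over directions the integrand of \eqref{weak} is continuous for $a,b>0$ and bounded by $Cb^\lambda$ for bounded continuous $\psi$. The moment bounds give tightness and uniform integrability at the origin. So a subsequence converges weakly, for every $t\le0$, to a radial measure $g(t)$ that solves $\partial_tg=Q_0^+(g,g)-\nu_g\,g$ on $(-\infty,0]$. It obeys the same moment bounds, and has constant mass and energy. Moreover $\nu_g$ is bounded above, and bounded below by a multiple of $(1+|v|)^\lambda$. Therefore
\begin{equation}\label{duhamel}
g(t)=\int_{-\infty}^t\exp\Bigl(-\int_s^t\nu_{g}\Bigr)\,Q_0^+(g,g)(s)\dd s .
\end{equation}

In a background collision $|v'|^2$ is uniformly distributed on an interval of length $2|V||u|$. Since $|V|^2+|u|^2/4=(a^2+b^2)/2$ and $1-\lambda<2$, Lemma \ref{geometry}(i) gives $\langle|u|^{\lambda-1}|V|^{-1}\rangle\le Cb^{\lambda-2}$. Also $|v'|\le\sqrt2\,b$. Hence $Q_0^+(g,g)$ is a function, of the form
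\begin{equation}\label{gainkernel}
Q_0^+(g,g)(v)=\iint P(|v|,|v_1|,|v_2|)\,\frac{g(\dd v_1)}{|v_1|}\frac{g(\dd v_2)}{|v_2|},\qquad0\le P\le C|v|^{\lambda-1}.
\end{equation}
By \eqref{duhamel}, $g$ is a function bounded by a multiple of $|v|^{\lambda-1}(1+|v|)^{|\lambda|}$. In particular its entropy $\mc H(g)=\int g\log g$ is bounded.

The $H$-theorem holds for $g$. Indeed, test the equation with $\log G$, where $G=g+\epsilon e^{-|v|^2}$. Replacing $Q_0(g,g)$ by $Q_0(G,G)$ makes an error $O(\epsilon\log(1/\epsilon))$, and we let $\epsilon\to0$ using Fatou's lemma. Thus $\mc H(g(t))$ is non-increasing and the entropy production is integrable on $(-\infty,0]$.

Take $t_n\to-\infty$ such that $g(t_n+\cdot)$ converges weakly. The pointwise bound shows that $g(t_n+t)/|v|$ converges weakly in $L^1$. Then \eqref{gainkernel} and \eqref{duhamel} show that $g(t_n+t,v)$ converges for every $v\ne0$. By Fatou's lemma the limit produces no entropy, so it is the Maxwellian $\mc M$ with the mass and energy of $g$. The pointwise and moment bounds give $\mc H(g(t_n))\to\mc H(\mc M)$. Hence $\mc H(g(0))\le\mc H(\mc M)$, which forces $g(0)=\mc M$.
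\end{proof}

\section{One Generation of the Cascade}

Throughout this section the kernel is \eqref{kernel}.

\subsection{Admissible states}
The \emph{core} is the ball $|v|\le M$ and the \emph{halo} is its complement. Put $\fc=f\,\mathbf 1_{|v|\le M}$ and
\[
N=\int\fc,\qquad E=3Nw^2=\int|v|^2\fc,\qquad X=\int\frac{\fc}{|v|},\qquad F(\varrho)=\int_{|v|\ge\varrho}\fc .
\]
A halo particle has \emph{level} $m$ if $R_m/4<|v|\le R_{m-1}/4$. Level $m$ contains the disjoint \emph{zones}
\[
Z_{m,i}=\bigl\{v:\ \bigl||v|^2-R_m^2+iR_{m+1}^2\bigr|\le K^{-3}R_m^2\bigr\},\qquad0\le i<q .
\]
A halo particle in $Z_{m,i}$ is \emph{aligned} if $m\le1$ and $|y_{m,i}(v)|\le\frac14+iK^{-2}$. The other halo particles in the zones are \emph{stray}. Let $g_{m,i}$ be the aligned mass in $Z_{m,i}$, and let
\[
g_m=\sum_ig_{m,i},\qquad\tg_m=\sum_i\Bigl(1-\frac iq\Bigr)g_{m,i},\qquad U=\sum_{m\le-1}\Lambda^{m/4}g_m .
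\]
To control the whole halo, put $\phi_m=\max\{\Lambda^m,K^{m/\eta}\}$. Let $\phi(v)=H\phi_m$ for stray particles of level $m$, let $\phi(v)=\phi_m$ for the other halo particles of level $m$, and define
\[
J=\int_{|v|>M}\phi f .
\]

We call a radial function $0\le f\in L^1_2\cap L^\infty$ \emph{admissible} if
\begin{enumerate}
\item[(A1)] $N=1$ and $w=1/\eta$;
\item[(A2)] $F(\varrho)\le\frac12\varrho^{-k}$ for $\varrho\ge1$, $X\le2K\eta$, and $J\le1$;
\item[(A3)] $\tg_{-1}\ge\theta\Lambda^{-5/4}$, $U\le\theta$, and $g_0+g_1\le\eta^{-3}$;
\item[(A4)] $\fc$ is the endpoint of a curve satisfying \eqref{almost} on $[-A^{-1/2},0]$.
\end{enumerate}
The constant $C_0=C_0(K,\eta)$ in (A4) is fixed after Lemma \ref{secondary}.

\begin{proposition}\label{step}
Let $K$, then $\eta$, then $M$ be large enough, and let $f(0)$ be admissible. Then the solution exists up to a time $t_*\le\Lambda^{6/5}$ such that $N\ge1-C_K\theta$ and $w\le2/\eta$ on $[0,t_*]$, and the function
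\begin{equation}\label{renorm}
N(t_*)^{-1}K^{-3}f(t_*,v/K)
\end{equation}
is admissible.
\end{proposition}

The proof occupies the rest of this section. Put $\bar t=\Lambda^{6/5}$ and $\Theta(t)=\max\{e^{-\eta t},K^{-k}/4\}$. Let $[0,t_*]$ be the largest subinterval of $[0,\bar t\,]$ on which
\begin{equation}\label{boot}
\begin{gathered}
F(t,\varrho)\le\Theta(t)\varrho^{-k}\ \ (\varrho\ge1),\qquad X\le3K\eta,\qquad J\le2,\\
\tfrac12\le N\le2,\qquad w\ge1/(K\eta).
\end{gathered}
\end{equation}
By Lemma \ref{geometry}(i), $\nu_f\le C\int|v|^\lambda f\le C(X+\|f\|_{L^1})$, so the solution exists beyond $t_*$. We shall show that only the bound on $w$ can be saturated at $t_*$, and that $t_*<\bar t$. All estimates below hold on $[0,t_*]$, and all terms $o(1)$ are uniform in time and in the admissible datum.

\subsection{Secondary collisions}
A window collision is \emph{principal} if it involves one core particle and one halo particle and its level satisfies $R_m\ge M^2$. Collisions that are neither principal nor background collisions of two core particles are \emph{secondary}.

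In a principal collision of level $m$ the halo particle lies in a zone $Z_{m,i}$, and only the window $(m,i)$ is involved. Both outgoing particles belong to the halo. After an ejection, their speeds lie in $[0.5R_m,0.85R_m]$, so they have level $m$ and are in no zone. After a kick, the former core particle lies in $Z_{m+1,0}$. By conservation of energy, the other particle lies in $Z_{m,i+1}$, or has level $m$ and is in no zone if $i=q-1$.

\begin{lemma}\label{secondary}
Under \eqref{boot} the following holds.
\begin{enumerate}
\item[(i)] Collisions that are not principal produce halo particles of total weight $\phi$ at a rate $o(1)$.
\item[(ii)] Collisions involving a halo particle produce core particles at a rate $o(M^{-k})$.
\item[(iii)] Collisions that are not principal change $N$ and $E$ at a rate $o(1)$. Secondary collisions increase $X$ at a rate $o(1)$.
\item[(iv)] A halo particle of level $-1$, $0$ or $1$ undergoes secondary collisions at a rate $o(1)$.
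\item[(v)] $\fc$ satisfies \eqref{almost} with a constant that depends only on $\lambda,K,\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi(r)=\max\{(\delta r)^\lambda,(\delta r)^{-1/\eta}\}$ for $r\ge M$, and let $\psi(r)=\psi(M)=M^{k-|\lambda|/2}$ for $r\le M$. In the halo $\psi\lesssim\phi\lesssim\psi$. The function $\psi$ is non-increasing, and $\psi(r)\le\psi(b)(b/r)^{|\lambda|}$ for $r\le b$. By Lemma \ref{geometry}(iii) and $|\lambda|<1$, the mean of $\psi(|v'|)$ in any collision is $\lesssim\psi(b)$.

We first bound the rate at which a halo particle of speed $b$ has secondary collisions with slower particles. The mass of the ball of radius $b$ is $\lesssim1+1/\psi(b)$. So the background contributes
\[
\lesssim Ab^\lambda\bigl(1+1/\psi(b)\bigr)\lesssim AM^\lambda=M^{-3|\lambda|/4}.
\]
By Lemma \ref{geometry}(ii), $W(a,b)\lesssim(\delta b)^\lambda(M\delta b/a)^{|\lambda|}=(M\delta)^{|\lambda|}(\delta a)^\lambda$. So window collisions with halo particles contribute $\lesssim(M\delta)^{|\lambda|}J$. Secondary window collisions with core particles require $b\le2M^2$, and contribute $\lesssim M\delta^{1+\lambda}b^{1+\lambda}X\lesssim M^{-90}$. The total rate is thus $\lesssim M^{-3|\lambda|/4}$. It follows that secondary collisions involving a halo particle produce total weight $\psi$ at a rate $\lesssim M^{-3|\lambda|/4}J$. Dividing by $\psi(M)$ gives (ii).

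In the same way, a core particle has window collisions with slower particles at a rate
\begin{equation}\label{corewindow}
\lesssim M\delta^{1+\lambda}M^{1+\lambda}X\lesssim M^{-90}.
\end{equation}
A collision of two core particles produces a halo particle only if $b\ge M/\sqrt2$. Such collisions occur at a total rate $\lesssim AM^\lambda F(M/\sqrt2)=o(M^{-k})$. Since $\psi(M)\le M^k$, this completes (i).

A core particle has background collisions with the halo at a rate $\lesssim A\delta^{|\lambda|}J=o(1)$. Secondary window collisions involving a core particle occur at a total rate $\lesssim M^{-90}$. Together with the bounds above, this proves the assertion on $N$ and $E$. By Lemma \ref{geometry}(iv), window collisions increase $X$ at a rate
\[
\lesssim M\delta^{1+\lambda}\log(1/\delta)\int\frac f{|v|}\int|v|^\lambda f=o(1).
\]
Background collisions involving a halo particle increase it at a rate $\lesssim M^{-3|\lambda|/4}J$, because $1/b\le\psi(b)$. This proves (iii).

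For (iv) it remains to consider collisions with faster particles. The background contributes $\lesssim A\delta^{|\lambda|}J$. Here $a\gtrsim1/\delta$, so $W(a,b)\lesssim(M/a)^{|\lambda|/2}(\delta b)^{\lambda/2}\lesssim(M\delta)^{|\lambda|/2}\psi(b)$. The windows therefore contribute $o(1)$.

Finally, a core particle has principal collisions at a rate at most $2DJ\le4D$, because $\kappa_m\le\phi_m$. With \eqref{boot} and the bounds above, this gives (v).
\end{proof}

Property (v) persists, with a larger constant, if we apply the rescaling \eqref{renorm} and replace time $t$ by $t_*+t/(\Lambda N(t_*))$. Indeed, by \eqref{scaling} this is a symmetry of the equation, and replacing the radius $M$ by $M/K$ adds an error $\lesssim AF(M/(K\sqrt2))=o(1)$ in \eqref{almost}. We take this larger constant as $C_0$. It was derived from \eqref{boot} alone.

Principal collisions only remove particles from the core. Hence, for $s\le t$,
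\begin{equation}\label{monotone}
N(t)\le N(s)+o(1),\qquad E(t)\le E(s)+o(1),
\end{equation}
and in particular $w\le2/\eta$. By (A4), Lemma \ref{secondary}(v) and Lemma \ref{relax}, we obtain the following fact. \emph{As $M\to\infty$, $\fc(t)$ is uniformly close, in the weak topology, to the Maxwellian with mass $N(t)$ and variance $w(t)^2$.} Because of the bound on $F$, this applies to test functions of quadratic growth. They may also have jumps on finitely many spheres.

\subsection{Principal collisions}
Call a core particle \emph{calm} if $|v|\le1/(10K)$, and call a kick calm if its core particle is calm. Put $\zeta=\exp(-\eta^2/(1000K^2))$. A halo particle of level $m$ makes principal kicks at a rate at most $\kappa_mN\le2\kappa_m$.

\begin{lemma}\label{rates}
Under \eqref{boot} the following holds.
\begin{enumerate}
\item[(i)] The core particles that are not calm have mass at most $\zeta$. After a calm kick of level $m\le0$, the former core particle is aligned in $Z_{m+1,0}$. If the halo particle was aligned in $Z_{m,i}$ with $i<q-1$, it becomes aligned in $Z_{m,i+1}$. An aligned particle of level $m\le0$ makes calm kicks at a rate at least $\kappa_m/3$.
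\item[(ii)] An aligned particle of level $m$ can eject only core particles with $|v|\ge\rho_m$. Moreover,
\[
D\int_{|v|\ge s}(1+|v|^2)\fc\le\zeta
\]
holds for $s=60$, and it holds for $s=1$ whenever $w\le1/(30\eta)$.
\item[(iii)] Let $m\ge1$ and $R_m\ge M^2$. The rate of principal ejections for any halo particle of level $m$ is at least $e^{\eta^2}$ times its rate of principal kicks. For an aligned particle of level $1$ the ejection rate is at least $e^{\eta^2}$, and the mean energy $|v|^2$ of the ejected core particles is at most $2\cdot10^4\rho_1^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds on the tails in (i) and (ii) hold for the Maxwellian with room to spare, since $w\le2/\eta$. Hence they hold for $\fc$. If $v$ is in the core and $v_*\in Z_{m,i}$, then
\[
|y_{m,i}(u)-y_{m,i}(v_*)|\le1.02\,|v|/\rho_m .
\]
Aligned particles have $|y_{m,i}(v_*)|\le0.35$. This gives the restriction in (ii). It also shows that $\chi(y_{m,i}(u))=1$ if $v$ is calm, $v_*$ is aligned and $m\le0$, which gives the lower bound on the rate in (i).

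In a calm kick of level $m\le0$ we have $|y_{m+1,0}(v'-v)|\le\frac1{10}$ and $|v|\le\rho_{m+1}/10$. So $|y_{m+1,0}(v')|\le\frac14$. Conservation of energy then gives
\[
|y_{m,i+1}(v_*')-y_{m,i}(v_*)|=\frac{\bigl||v|^2-|v'|^2+R_{m+1}^2\bigr|}{2R_m\rho_m}\le K^{-2}.
\]
This proves (i).

For (iii), let $\mu(s)=\int_{|v|\ge s}\fc/|v|$. Fix $v_*\in Z_{m,i}$ and let $b=|v_*|$. By Lemma \ref{geometry}(i), the push-forward of $\fc$ by $v\mapsto|u|^2$ has density $\mu(|b-r|)/(4b)$ at the point $r^2$. This density decreases as $r$ moves away from $b$. Kicks require $y_{m,i}(u)\in[-2,2]$, while ejections have their full weight $D$ on the intervals $\pm[4,8]$, which have the same length.

If $|y_{m,i}(v_*)|\ge8$, one of these two intervals lies between $b$ and the kicking window. The ratio of the two rates is then at least $D$. If $|y_{m,i}(v_*)|\le8$, then $|b-r|\le20\rho_m\le20\rho_1$ on both intervals. In this case the ejection rate is at least $D\kappa_m\rho_m\,\mu(20\rho_1)$, and the ratio is at least $D\mu(20\rho_1)/X$. Now
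\[
\mu(20\rho_1)=\sqrt{2/\pi}\,\frac Nw\,e^{-200\rho_1^2/w^2}+o(1)\ge e^{-201\eta^2},
\]
because $\rho_1/w\le\eta$. This gives the first two claims in (iii). Finally $\rho_1/w\ge\eta/(2K)$ is large, so the Maxwellian approximation gives
\[
\int_{|v|\ge100\rho_1}|v|^2\fc\le\rho_1^3\,\mu(20\rho_1).
\]
Thus particles faster than $100\rho_1$ contribute at most $\rho_1^2$ to the mean energy.
\end{proof}

\subsection{The balance of the halo}
We call a quantity \emph{negligible} if it is bounded by $C_K\eta^{-3}$ for $\eta$ and then $M$ large. Such quantities are much smaller than $\theta$, and remain negligible after integration over $[0,\bar t\,]$. Since $J\le2$ and $\kappa_m\le\phi_m$, stray particles make principal kicks at a total rate at most $4/H$, which is negligible. By Lemma \ref{secondary}(i) and (iv), secondary collisions have a negligible effect on $g_m$ and $\tg_m$ for $|m|\le1$, and they increase $U$ by a negligible amount. From now on, kicks and ejections are understood to be principal.

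\begin{lemma}\label{halo}
On $[0,t_*]$ we have
\begin{gather}
g_1(t)\le\eta^{-3}\exp(-e^{\eta^2}t)+C_Ke^{-\eta^2},\label{g1}\\
\int_0^{t_*}g_0\dd t\le15\theta,\qquad g_0\le\theta,\qquad U\le2\theta,\label{upper}\\
J\le1+C_K\theta,\qquad N\ge1-C_K\theta,\label{JN}\\
\tg_{-1}\ge\tfrac12\theta\Lambda^{-5/4}.\label{lower}
\end{gather}
Moreover, the total number of ejections made by stray particles is negligible, and $t_*<\bar t$.
\end{lemma}

\begin{proof}
\emph{Step 1. Levels $0$ and $1$.} Aligned particles of level $1$ are produced at a rate at most $C_K$, since $J\le2$. By Lemma \ref{rates}(iii), $g_1'\le C_K-e^{\eta^2}g_1$. This gives \eqref{g1} and $\int g_1\dd t\le C_Ke^{-\eta^2}$.

Let $n_m$ be the number of ejections made by aligned particles of level $m$ during $[0,t_*]$. Each removes energy at least $\rho_m^2$ from the core, and $E(0)=3/\eta^2$. Hence
\begin{equation}\label{n01}
n_0\le4\theta/K^2,\qquad n_1\le4\theta .
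\end{equation}
Calm kicks produce aligned particles of level $1$ at a rate at least $g_0/3$. Up to a negligible amount, all these particles are ejected. So $\int g_0\dd t\le15\theta$.

\emph{Step 2. The outer levels.} An aligned particle of level $m\le-2$ kicks at a rate at most $2\kappa_m$, and each kick adds at most $\Lambda^{(m+1)/4}$ to $U$. So $U'\le2\Lambda^{-7/4}U$ up to a negligible term. As $\bar t\Lambda^{-7/4}$ is small, $U\le2\theta$. Consequently,
\begin{equation}\label{Lbound}
\sum_{m\le-1}\kappa_mg_m\le2\theta\Lambda^{-3/4}.
\end{equation}
It follows that $g_0'\le5\theta\Lambda^{-3/4}$. Multiplying by $2g_0$ and integrating, we get $g_0^2\le\eta^{-6}+150\,\theta^2\Lambda^{-3/4}\le\theta^2$. This proves \eqref{upper}.

\emph{Step 3. The functional $J$.} We list the effect of principal collisions, using $\phi_{m+1}\le\Lambda\phi_m$.

An ejection by a stray particle of level $m$ decreases $J$ by $(H-2)\phi_m$. A kick by such a particle increases $J$ by at most $H\Lambda\phi_m$. For $m\ge1$, Lemma \ref{rates}(iii) shows that the kicks cancel less than half of the decrease. For $m\le0$, a calm kick increases $J$ by at most $\Lambda\phi_m$. So kicks by stray particles of these levels increase $J$ at a rate at most $C_K(1/H+\zeta)J$, which is negligible.

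An ejection or a calm kick by an aligned particle of level $m\le0$ increases $J$ by at most $\Lambda$, and so does an ejection by an aligned particle of level $1$. By \eqref{upper}, \eqref{n01}, \eqref{Lbound} and Lemma \ref{rates}(ii), there are at most $C_K\theta$ such collisions. The remaining kicks by aligned particles increase $J$ at a rate at most $C_KH(\zeta J+g_1)$, whose integral is negligible.

Let $n_m^{s}(t)$ count the ejections by stray particles of level $m$ up to time $t$. We have shown that
\[
J(t)+\frac H4\sum_m\phi_m\,n^s_m(t)\le1+C_K\theta .
\]
Put $m_0=\eta^{9/4}$. The levels $m\ge-m_0$ contribute at most $8K^{m_0/\eta}/H$ to $\sum n_m^s$. A stray particle ejects at a rate at most $2D\kappa_m$, so the levels $m<-m_0$ contribute at most $C_KD\,(K^{1/\eta}/\Lambda)^{m_0}$. Both amounts are negligible. We have now counted all principal collisions, and their total number is at most $C_K\theta$. This proves \eqref{JN}.

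\emph{Step 4. The duration.} A calm kick by an aligned particle of level $m$ decreases $\tg_m$ by $1/q$. We have $g_{-1}\le2\theta\Lambda^{1/4}$. By Lemma \ref{rates}(i) and (ii), up to a negligible term,
\[
\tg_{-1}(t)\ge\theta\Lambda^{-5/4}-\frac{4\theta\Lambda^{-3/4}\,\bar t}{q}.
\]
Since $\Lambda^{17/10}/K^2$ is small, \eqref{lower} follows.

Calm kicks therefore feed $\tg_0$ at a rate at least $\theta\Lambda^{-9/4}/6$. The losses of $\tg_0$ are bounded by $n_0+(2/q)\int g_0\dd t$ plus a negligible amount. Hence
\[
g_0(t)\ge\tg_0(t)\ge\tfrac16\,\theta\Lambda^{-9/4}\,t-400\,\theta/K^2 .
\]
If $t_*=\bar t$, this gives $\int g_0\dd t\ge\theta\bigl(\Lambda^{3/20}/12-400\Lambda^{6/5}K^{-2}\bigr)$. For $K$ large this contradicts \eqref{upper}.
\end{proof}

\subsection{The shape of the core}

\begin{lemma}\label{core}
At time $t_*$, the bounds on $X$ and on $F$ in \eqref{boot} are strict.
\end{lemma}

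\begin{proof}
Suppose that one of them is saturated along a sequence $M\to\infty$. We may assume that $\fc(t_*)$ converges weakly to a Maxwellian $\mc M$.

\emph{The bound on $X$.} Suppose that $X(t_*)=3K\eta$, so that $X'(t_*)\ge0$. By Lemma \ref{secondary}(iii),
\[
X'\le A\int\frac{Q_0^+(\fc,\fc)}{|v|}-A\int\frac{\nu_{\fc}\,\fc}{|v|}+o(1).
\]
The first integral is a quadratic form in $\fc$. Its averaged kernel is continuous for $a,b>0$ and is bounded by $Cb^{\lambda-1}\le Ca^\lambda b^{-1}$. The pairs with $a\le\epsilon$ contribute at most $C\epsilon^{1+\lambda}X^2$, so this integral converges to the corresponding one for $\mc M$. For the same reason, $\nu_{\fc}\to\nu_{\mc M}$ locally uniformly. Moreover $\fc/|v|$ converges weakly to $\mc M/|v|$ plus an atom at the origin, of mass
\[
3K\eta-\int\mc M/|v|\ge2K\eta .
\]
Since $Q_0(\mc M,\mc M)=0$, we obtain $\limsup X'(t_*)/A\le-2K\eta\,\nu_{\mc M}(0)<0$. This is a contradiction.

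\emph{The bound on $F$.} Suppose that $F(t_*,\varrho)=\Theta(t_*)\varrho^{-k}$ for some $\varrho\in[1,M]$. Then $\partial_tF(t_*,\varrho)\ge-\eta F(t_*,\varrho)$. The mass of $\mc M$ outside a ball of radius $r\ge1$ is smaller than $K^{-k}r^{-k}/8$, so necessarily $\varrho\to\infty$. By \eqref{boot},
\[
F(\varrho/\sqrt2)\lesssim F(\varrho),\qquad F(1.1\varrho)\le10^{-4}F(\varrho),\qquad F(\sqrt\varrho)\to0 .
\]

Consider first the background collisions of two core particles. They change $F(\varrho)$ only if $b\ge\varrho/\sqrt2$. Those with $a\ge\sqrt\varrho$ contribute $o(A\varrho^\lambda F(\varrho))$. If $a\le\sqrt\varrho$, then $|u|=b(1+o(1))$, and each outgoing $|v'|^2/b^2$ is asymptotically uniform on $[0,1]$. The mean change in the number of particles with speed at least $\varrho$ is then
\[
2\bigl(1-\varrho^2/b^2\bigr)_+-\mathbf 1_{b\ge\varrho}+o(1).
\]
This is $o(1)$ for $b<\varrho$, at most $-\frac12$ for $\varrho\le b\le1.1\varrho$, and at most $1+o(1)$ for larger $b$. So these collisions make a negative total contribution to $\partial_tF$.

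By \eqref{corewindow} and Lemma \ref{secondary}(ii), all other gains amount to $o(1)F(\varrho/\sqrt2)+o(M^{-k})=o(F(\varrho))$.

On the other hand, let $v$ be a core particle with $|v|\ge\varrho$, and let $v_*$ be aligned in a zone $Z_{-1,i}$. As the direction of $v_*$ varies, $y_{-1,i}(u)$ is uniformly distributed on an interval. Its center lies in $[-1,1]$, and its half-length lies between $0.9|v|/K$ and $1.1|v|/K$. So $4\le|y_{-1,i}(u)|\le M$ with probability at least $\frac12$. By \eqref{lower}, the particle $v$ is ejected at a rate at least $D\kappa_{-1}g_{-1}/2\ge3\eta$. Altogether $\partial_tF(t_*,\varrho)\le-2\eta F(t_*,\varrho)$, which is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{step}}
By \eqref{monotone} and Lemmas \ref{halo} and \ref{core}, the interval $[0,t_*]$ ends because
\[
w(t_*)=1/(K\eta).
\]
We first show that level $0$ has been filled. Let $t_1$ be the first time at which $w=1/(40\eta)$. By \eqref{monotone} and \eqref{JN}, we have $w\le1/(30\eta)$ on $[t_1,t_*]$, and
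\[
E(t_1)-E(t_*)\ge\eta^{-2}/1000 .
\]

We examine how this energy leaves the core. Each core particle is kicked at a rate at most $C_K\theta$, so kicks remove at most $C_K\theta\eta^{-2}$, which is negligible. Ejections of particles faster than $60$ remove a negligible amount by Lemma \ref{rates}(ii). The other ejections by stray particles are negligible in number, and each removes at most $60^2$. Ejections by aligned particles of levels $m\le0$ remove a negligible amount during $[t_1,t_*]$, again by Lemma \ref{rates}(ii).

So at least half of the energy drop is due to aligned particles of level $1$. By Lemma \ref{rates}(iii) they make at least $c\theta$ ejections during $[t_1,t_*]$. Up to a negligible amount, these particles were produced during the same interval by kicks of aligned particles of level $0$. Therefore, with a smaller $c$,
\begin{equation}\label{filled}
\int_{t_1}^{t_*}g_0\dd t\ge c\theta .
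\end{equation}
Since $g_0\le\theta$, this shows that $t_*\ge c$. It also shows that $g_0(t_2)\ge c\theta/\bar t$ for some $t_2\in[t_1,t_*]$.

Up to negligible terms, $g_0-\tg_0$ increases at a rate at most $2g_0/q$. After $t_1$, $\tg_0$ decreases at a rate at most $2g_0/q$, again up to negligible terms. By \eqref{upper},
\begin{equation}\label{newlower}
\tg_0(t_*)\ge c\,\theta\Lambda^{-6/5}-C\theta/K^2\ge2\theta\Lambda^{-5/4}
\end{equation}
for $K$ large.

We now check that \eqref{renorm} is admissible. The rescaling turns level $m$ into level $m-1$, and divides masses by $N(t_*)=1+O(C_K\theta)$. It moves the particles with $M/K<|v|\le M$ from the core to the halo. Their mass is $\lesssim M^{-k}$ and their energy is $\lesssim M^{2-k}$, so (A1) holds up to an error $o(1)$.

To have (A1) exactly, we measure mass and energy at the end of the step in the ball $|v|\le M/K$. That is, in \eqref{renorm} and in the last inequality of \eqref{boot} we read $N(t_*)$ and $w$ as the mass and width of $f\,\mathbf 1_{|v|\le M/K}$. Under the bound on $F$ these differ from the previous quantities by $o(1)$, and none of the estimates above is affected.

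Since $t_*\ge c$, we have $\Theta(t_*)=K^{-k}/4$. This gives the new bound on $F(\varrho)$ for $\varrho\ge K$. For $1\le\varrho\le K$ it follows from the Maxwellian approximation, as the new width is $1/\eta$. The new value of $X$ is at most $6\eta\le2K\eta$.

Next we consider $J$. We have $\phi_{m-1}\le K^{-1/\eta}\phi_m$, and no halo particle becomes stray under the rescaling. The particles moved out of the core contribute $\lesssim\psi(M)M^{-k}=o(1)$. So the new value of $J$ is at most
\[
K^{-1/\eta}(1+C_K\theta)+o(1)\le1,
\]
because $\theta=K^2\eta^{-2}$ is much smaller than $1/\eta$. This proves (A2).

The first inequality of (A3) is \eqref{newlower}. The new value of $U$ is at most $2\Lambda^{-1/4}(U+g_0)\le6\Lambda^{-1/4}\theta\le\theta$. The new $g_0$ comes from the old $g_1$, which is at most $C_Ke^{-\eta^2}$ by \eqref{g1} and $t_*\ge c$. The new $g_1$ comes from stray particles of level $2$, whose mass is at most $2/H$. This proves (A3).

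Finally, (A4) follows from $t_*\ge c$ and from our choice of $C_0$. \qed

\section{Proof of the Main Theorem}

Choose $K,\eta,M$ as in Proposition \ref{step}. We take $\eta$ so large that
\begin{equation}\label{gain}
\beta:=1-C_K\theta>\max\bigl\{\Lambda^{-1},K^{-3(1-1/p)}\bigr\},
\end{equation}
where $C_K$ is the constant of that proposition. We take $M$ so large that the integral in \eqref{smallh} is at most $\varepsilon$.

Let $f_0$ be the sum of two functions. The first is the centered Maxwellian whose restriction to the core has $N=1$ and $w=1/\eta$. The second is a smooth nonnegative radial function of mass $\theta/\Lambda$, supported in $\{|y_{-1,0}|\le\frac14\}$. Then $f_0$ is a positive radial Schwartz function. The part of the Maxwellian outside the core is smaller than any power of $1/M$, so (A1)--(A3) hold. Condition (A4) holds with the constant curve. Thus $f_0$ is admissible.

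Applying Proposition \ref{step} repeatedly, we obtain solutions $f_j$ on intervals $[0,t_j]$, $j\ge0$, with $t_j\le\Lambda^{6/5}$. Each starts from the rescaled endpoint of the previous one. Let $\mc N_j\ge\beta^j$ be the product of the first $j$ mass factors in \eqref{renorm}, and put
\[
T_j=\sum_{l<j}\frac{t_l}{\Lambda^l\mc N_l}.
\]
By \eqref{scaling} and uniqueness, the solution with datum $f_0$ is given on $[T_j,T_{j+1}]$ by
\[
f(t,v)=\mc N_jK^{3j}f_j\bigl(\Lambda^j\mc N_j(t-T_j),K^jv\bigr).
\]
By \eqref{gain}, $T=\lim T_j$ is finite.

Each $f_j$ has mass at least $\frac14$ in the unit ball, by Chebyshev's inequality. So, for $T_j\le t\le T_{j+1}$, the function $f(t)$ has mass at least $\beta^j/4$ in the ball of radius $K^{-j}$. H\"older's inequality and \eqref{gain} give
\[
\|f(t)\|_{L^p}\ge c\,\bigl(\beta K^{3(1-1/p)}\bigr)^j\longrightarrow\infty .
\]
Hence $T$ is the maximal time of existence. Dividing the kernel by $A$ only rescales time, and it puts the kernel in the form $|u|^\lambda(1+h)$. This proves Theorem \ref{main}. \qed

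\end{document}
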